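\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\Pic}{\mathrm{Pic}}
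\newcommand{\tp}{\operatorname{top}}

\begin{document}

\title{Zeta statistics and class groups of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be an odd prime and let $\bbF_q$ be a fixed finite field, with $q$ prime to $\ell$ and large in terms of $\ell$. We show that the $\ell$-torsion in the class group of a smooth plane curve of degree $d$ over $\bbF_q$ has average size $2+O(q^{-d/2})$, in agreement with the heuristics of Cohen--Lenstra and Friedman--Washington. The proof describes the cohomology of the $\ell$-torsion cover of the space of smooth plane curves in a range quadratic in $d$, in terms of contact curves of small degree, and it bounds the remaining cohomology in the Hadamard norm of Bilu, Das and Howe.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Bertini statistics}
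Let $V_d$ be the space of ternary forms of degree $d$, let $N=\dim V_d$, and let $U_d\subset V_d$ be the set of $f$ for which the curve $C_f\subset\bbP^2$ is smooth. These curves have genus $g=\binom{d-1}{2}$. Poonen \cite{Po} found the limit of $q^{-N}|U_d(\bbF_q)|$, and Vakil and Wood \cite{VW} found its motivic counterpart. The cohomology of $U_d$ stabilizes in a range linear in $d$ \cite{To,DH}. Bilu, Das and Howe \cite{BDH} proposed to measure such asymptotics by the \emph{Hadamard norm} of a zeta function,
\[ \Big\|\prod_a(1-at)^{-k_a}\Big\|_H=\sum_a|k_a|\,|a|, \]
and to prove them by combining control of weights with bounds on Betti numbers.

The sieves behind these results compute statistics of $C_f$ that are assembled from local conditions, such as the distribution of the number of rational points \cite{BDFL,Ho}. They do not reach the structure of the class group $\Pic^0(C_f)(\bbF_q)$.

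\subsection{Class groups}
The heuristics of Cohen and Lenstra \cite{CL}, transposed to curves by Friedman and Washington \cite{FW}, predict that the $\ell$-torsion of the class group of a random curve has average size $2$. Achter \cite{Ac} computed such averages for families with large monodromy in the limit $q\to\infty$. For fixed $q$ and growing genus, the main results are those of Ellenberg, Venkatesh and Westerland \cite{EVW} and of Landesman and Levy \cite{LL}. They concern covers of the line of bounded degree and rest on the topology of Hurwitz spaces. Plane curves have unbounded gonality, and we know of no earlier result on this average for them with $q$ fixed and $\ell$ odd.

\begin{maintheorem}\label{thm:A}
For every odd prime $\ell$ there is a $q_0$ such that, for every prime power $q\geq q_0$ prime to $\ell$,
\[ \frac{1}{|U_d(\bbF_q)|}\sum_{f\in U_d(\bbF_q)}\big|\Pic^0(C_f)(\bbF_q)[\ell]\big|=2+O(q^{-d/2})\qquad(d\to\infty). \]
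\end{maintheorem}

There is no other condition on the characteristic, and none on $q$ or $d$ modulo $\ell$. Since a non-trivial $\ell$-torsion group has at least $\ell$ elements, we obtain:

\begin{corollary}
For such $q$, the proportion of smooth plane curves of degree $d$ over $\bbF_q$ with class number prime to $\ell$ is at least $\frac{\ell-2}{\ell-1}-O(q^{-d/2})$.
\end{corollary}

\subsection{Contact curves and the Hadamard norm}\label{ss:introB}
Let $\widetilde U_d\to U_d$ be the finite \'etale cover with fibres $\Pic(C_f)[\ell]$. Some torsion points have a visible cause. For example, if $f=u^\ell-\Delta w$ with $\deg\Delta=\ell$, then $\Delta$ cuts out a divisor $\ell D$ on $C_f$, and $\calO(D)(-1)$ is $\ell$-torsion. Such curves form a family of codimension only $O(d)$. Given an integer $e$, we collect the points of this kind in the closed subset
\[ \calE_d=\{(f,v)\in\widetilde U_d:\ H^0(C_f,v^{\otimes c}(e))\neq0\text{ for all }c\in\bbF_\ell\}. \]
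The Weil pairing and a choice of $\ell$-th root of unity carry $\calE_d$ to a subset $\calE'_d$ of the dual cover. It is independent of the choice, so it is a twisted form of $\calE_d$ over $\bbF_q$.

\begin{maintheorem}\label{thm:B}
Let $\ell$ be an odd prime. There are $c,C>0$, and a choice of $e$ asymptotic to a small multiple of $d$, such that for all large $d$ and all $q>\ell$ prime to $\ell$:
\begin{enumerate}
\item for $n>2N-cd^2$ there is a Frobenius-equivariant isomorphism of geometric cohomology groups
\[ H^n_c(\widetilde U_d,\Ql)\cong H^n_c(\calE_d,\Ql)\oplus H^n_c(\calE'_d,\Ql); \]
\item we have
\[ \left\|\frac{Z_{\widetilde U_d}(q^{-N}t)}{Z_{\calE_d}(q^{-N}t)\,Z_{\calE'_d}(q^{-N}t)}\right\|_H\leq\big(Cq^{-c/2}\big)^{d^2}. \]
\end{enumerate}
\end{maintheorem}

Each of $\calE_d$ and $\calE'_d$ consists of a copy of $U_d$ and a part of codimension at least $d/2$. This accounts for the number $2$ in Theorem~\ref{thm:A}.

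\begin{remark}
We obtain only the first moment. The higher moments remain open, as does the case of small $q$.
\end{remark}

\subsection{Obstacles and strategies}
The cover $\widetilde U_d$ has degree $\ell^{2g}$, so counting its points over a fixed field requires a range of cohomological degrees of order $d^2$. This is far beyond the known stable range of $U_d$. We also have no compactification that would allow a comparison with characteristic zero.

Our approach is to reduce the \emph{coefficients} modulo $\ell$. Let $W=\Pic(C_f)[\ell]$. A high power of the augmentation ideal of $\bbZ_\ell[W]$ is a lattice whose reduction is made of polynomial functors of $W$ of large degree, and we show that these are acyclic in a quadratic range once contact curves are taken into account. When the degree is a small multiple of $d^2$, we use a Fourier expansion over configurations of points in the plane. For larger degrees we degenerate to curves with many cusps, and use the cusps to lower the degree until the first method applies.

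Several ingredients have precedents. Our resolutions of the discriminant follow \cite{To,DH}. Cayley--Bacharach sets were used beyond the stable range by Banerjee \cite{Ba}. Fourier expansion of sheaves is the basis of the geometric circle method of Browning and Sawin \cite{BS}. Vanishing theorems for large polynomial coefficients appear for braid groups in \cite{BDPW,MPPR}, and modular polynomial coefficients for finite symplectic groups are studied in \cite{DV}. The bound on the number of Frobenius eigenvalues is an equivariant form of the method of Bombieri \cite{Bo} and Adolphson--Sperber \cite{AS}.

\subsection{Organization}
Section~\ref{s:rec} collects standard facts. Section~\ref{s:contact} stratifies spaces of plane curves by their contact curves. The two vanishing theorems are proved in \S\ref{s:sym} and \S\ref{s:mid}, and \S\ref{s:lattice} deduces Theorem~\ref{thm:B}-(1). Section~\ref{s:count} proves Theorem~\ref{thm:B}-(2) and Theorem~\ref{thm:A}.

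\section{Recollections}\label{s:rec}
In this section we fix conventions and recall some algebra and plane geometry. Until \S\ref{s:count}, varieties are over $\overline\bbF_q$ and Tate twists are omitted.

\subsection{Cohomology}
Let $\Lambda$ be a finite extension of $\bbF_\ell$ receiving a non-trivial additive character $\psi$ of the prime field of $\bbF_q$. We write $\calL_\psi(F)$ for the Artin--Schreier sheaf of a function $F$, and extend $\bbF_\ell$-sheaves to $\Lambda$ without comment. On $\bbA^1$, let $\Lambda_*$ and $\Lambda_!$ be the derived direct image and the extension by zero of the constant sheaf on $\bbG_m$.

For a bounded above complex $K$ on $Y$, let $\tp(Y,K)$ be the largest $n$ with $H^n_c(Y,K)\neq0$. For $Y$ smooth and equidimensional put
\[ h_i(Y,K)=H_c^{2\dim Y-i}(Y,K),\qquad \nu(Y,K)=2\dim Y-\tp(Y,K). \]
For $K$ lisse, $h_i(Y,K)$ is dual to $H^i(Y,K^\vee)$. Upper bounds for $\tp$ pass to extensions, direct summands and homotopy orbits under finite groups. If $K$ has a left resolution whose $a$-th term has $\nu\geq\gamma-a$, then $\nu(Y,K)\geq\gamma$. For a morphism $Y\to B$ we have $\tp(Y,K)\leq2\dim B+\max_b\tp(Y_b,K)$.

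\subsection{Polynomial functors}
Let $M$ be an $\bbF_\ell$-vector space of finite dimension at least $2$, and put $\tau(M)=(\ell-1)\dim M$. We use the graded algebras
\[ S(M)=\mathrm{Sym}(M),\qquad \Sb(M)=S(M)/(x^\ell),\qquad Q(M)=S(M)/(x^\ell y-xy^\ell), \]
where $x,y$ range over $M$. There are natural isomorphisms
\[ \Sb^j(M^\vee)\cong\Sb^j(M)^\vee\cong\Sb^{\tau(M)-j}(M). \]
A monomial is \emph{reduced} if its exponents are less than $\ell$.

\begin{lemma}\label{lem:res}
Both $\Sb^j(M)$ and $Q^j(M)$ have $\mathrm{GL}(M)$-equivariant left resolutions whose $a$-th term is a sum of modules $S^{j-b}(M)\otimes\wedge^cM$ with $0\leq b\leq\ell(a+1)$ and $c\leq a+1$. For $j\geq1$, evaluation identifies $Q^j(M)$ with the space of functions on $M^\vee$ spanned by the reduced monomials of degree in $[1,j]$ and congruent to $j$ modulo $\ell-1$. In particular $Q^j/Q^{j-\ell+1}=\Sb^j$ for $j\geq\ell$.
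\end{lemma}
\begin{proof}
For $\Sb$ use the Koszul complex. The ideal defining $Q$ is generated by the maximal minors of the matrix with rows $(x_i)$ and $(x_i^\ell)$. Its zero locus is the union of the lines defined over $\bbF_\ell$, which has the expected codimension. So the Eagon--Northcott complex \cite[\S A2.6]{Ei} is a resolution, and $Q$ is Cohen--Macaulay. It is generically reduced, hence reduced, and this gives the description by functions.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $M$ be a constructible $\bbF_\ell$-sheaf and $h_*$ a homological functor on sheaves with $h_i=0$ for $i\ll0$. If $h_i(M^{\otimes a})=0$ for $i<\gamma$ and $0\leq a\leq s$, then $h_i(F(M))=0$ for $i<\gamma$ and every polynomial functor $F$ of degree at most $s$ on finite-dimensional $\bbF_\ell$-spaces.
\end{lemma}
\begin{proof}
The $s$-th cross effect of $F$ is multi-additive, so its value at $(M,\dots,M)$ is a sum of copies of $M^{\otimes s}$. Its natural map to $F(M)$ has cokernel of degree less than $s$ and kernel of degree at most $s$. Induct on $s$, and then on $i$.
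\end{proof}

The algebra $\bigoplus_jH_*(\mathfrak S_j,M^{\otimes j})$ is free graded-commutative on $M$ and its images under the admissible Dyer--Lashof operations \cite[I.4.1]{CLM}. These operations are natural and additive. As $\ell$ is odd, each non-trivial one has homological degree at least its weight. Hence
\begin{equation}\label{eq:DL}
H_b(\mathfrak S_j,M^{\otimes j})=\bigoplus_{a\leq b}S^{j-a}(M)\otimes F_{a,b}(M),\qquad\deg F_{a,b}\leq a.
\end{equation}

\subsection{Group rings}
Let $I\subset\bbZ_\ell[M]$ be the augmentation ideal and $\bar I$ its image in $\bbF_\ell[M]$. Then $\bar I^a/\bar I^{a+1}=\Sb^a(M)$ \cite{Je}. If we view $\bbF_\ell[M]$ as the functions on $M$, then $\bar I^a$ consists of the polynomial functions of degree at most $\tau(M)-a$. The first assertion below is due to Passi \cite{Pa}.

\begin{lemma}\label{lem:ring}
For $a\geq1$ we have $I^a/I^{a+1}=Q^a(M)$. For $J\geq1$, the graded pieces of $I^J/\ell I^J$ are $Q^a(M)$ for $J\leq a<J+\ell-1$ and $\Sb^a(M)$ for $a\geq J+\ell-1$.
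\end{lemma}
\begin{proof}
For $x=[w]-1$, the relation $(1+x)^\ell=1$ gives $x^\ell\in-\ell x(1+I)$. So $S^a(M)\to I^a/I^{a+1}$ factors through $Q^a(M)$. Applying the characters of $M$ and dividing by $(\zeta_\ell-1)^a$ recovers evaluation on $M^\vee$, so the map from $Q^a(M)$ is injective. Multiplication by $-\ell$ induces the inclusion $Q^a\subset Q^{a+\ell-1}$, and the second assertion follows.
\end{proof}

\subsection{Plane curves}\label{ss:plane}
In any characteristic, the reduced plane curves of degree $d$ with total $\delta$-invariant $k$ form a subset of codimension at least $k$ in $V_d$ (\cite[Theorem~1.2]{Ty}, \cite[Proposition~2.7]{CHT}).

For a finite set $T$ put $\mathcal I_T=\bigcap_{p\in T}\mathfrak m_p^{m+2}$, where $m$ is chosen below. If $T$ is general and $|T|\leq k^2$, then
\begin{equation}\label{eq:fat}
H^1(\mathcal I_T(n))=0\quad\text{for }n\geq(m+3)k.
\end{equation}
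Indeed, by semicontinuity we may take $T$ inside a complete intersection of type $(k,k)$. The $r$-th power of its ideal is resolved by $\calO(-(r+1)k)^r\to\calO(-rk)^{r+1}$.

The next lemma is a standard application of the Serre construction, as in \cite{La}.

\begin{lemma}\label{lem:interp}
Suppose that a finite set $\Sigma\subset\bbP^2$ has at most $ke$ points on each curve of degree $e$, for all $e$. Then $\Sigma$ imposes independent conditions on forms of degree $3k$.
\end{lemma}
\begin{proof}
Let $\Sigma'$ be a minimal dependent subset. It lies on a curve of degree at most $\sqrt{2|\Sigma'|}$, so $|\Sigma'|\leq2k^2$. It has the Cayley--Bacharach property, so it is the zero scheme of a section of a rank two bundle $\mathcal V$ with $c_1=3k+3$. Since $c_1^2>4c_2$, Schwarzenberger's inequality shows that $\mathcal V$ is unstable. Thus the largest $a$ with $H^0(\mathcal V(-a))\neq0$ exceeds $c_1/2$. Such a section gives a curve of degree $e=c_1-a$ through $\Sigma'$, and $c_2(\mathcal V(-a))\geq0$ gives $|\Sigma'|\geq ae>ke$. This is a contradiction.
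\end{proof}

\subsection{Constants}
We choose, in this order, $\theta>0$ small in terms of $\ell$, an integer $m$ large in terms of $\theta$, and $\delta>0$ small in terms of $m$. The degree $d$ is large in terms of all three. Put
\begin{gather*}
J=\lfloor\theta d^2\rfloor,\qquad \gamma_1=\frac{J}{10^5\ell},\qquad\gamma=\frac{\delta^2d^2}{4},\qquad h=\binom m2,\\
\kappa=10^8,\qquad n_0=\Big\lfloor\frac d{10^{15}}\Big\rfloor,\qquad e_0=\frac{J}{1000d},\qquad e_1=\Big\lceil\frac{16J}{\kappa n_0}\Big\rceil .
\end{gather*}
Theorem~\ref{thm:B} will hold with $e=e_1$ and $cd^2=\gamma$. Since $\theta$ is small, a degree of size $O(J/d)$ is negligible compared with $d$, and its square is negligible compared with $J$.

\section{Contact curves}\label{s:contact}
In this section we cut spaces of plane curves into pieces on which no unexpected contact curve occurs.

\subsection{Frames}
We identify forms with polynomials on $\bbA^2=\{z\neq0\}$. At a point $p\in\bbA^2$, give the translated coordinates $x,y$ the weights $m$ and $m+1$. Let $f_p$ be the sum of the terms of $f$ of weight at most $m(m+1)$. These are the terms of degree at most $m$ and the term in $x^{m+1}$, so $f_p$ has $h+2m+2$ coefficients. We say that $f$ has a \emph{cusp} at $p$ if $f_p=\alpha y^m+\beta x^{m+1}$ with $\alpha\beta\neq0$. A cusp is unibranch and is resolved by one blow-up. It has $\delta$-invariant $h$ and conductor $\mathfrak m_p^{m-1}$.

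\begin{definition}
A finite set $T\subset\bbA^2$ is \emph{regular} if $H^1(\mathcal I_T(n))=0$ for $n\geq3d/4$. A \emph{frame} is a non-empty affine subspace $A\subset V_d$ defined by prescribing a cusp $f_p$ at each point of a regular set $T$, and the restriction of $f$ to a reduced curve $\Gamma$. We require that $\Gamma$ contain the line at infinity and have degree $e(A)\leq e_1$. A \emph{refinement} of $A$ is a frame $A'\subset A$ with the same $T$ and with $\Gamma'\supset\Gamma$.
\end{definition}

A regular set has at most $d^2/m^2$ points. Let $U_A\subset A$ be the open set where $C_f$ is smooth outside $T$, and put $X=\bbP^2\setminus\Gamma$. Over $U_A$ the curves are integral, and their normalizations $\widetilde C_f$ form a smooth family. We write $W$ for the self-dual local system $H^1(\widetilde C_f,\bbF_\ell)$.

\begin{lemma}\label{lem:kummer}
Let $f\in U_A$. A polynomial of degree at most $d/10$ which is an $\ell$-th power in the function field of $C_f$ is the $\ell$-th power of a polynomial.
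\end{lemma}
\begin{proof}
Homogenize it to the least possible degree $a\ell$. It is then the $\ell$-th power of a section of $\calO(a)$ on $\widetilde C_f$. By regularity, the conductor imposes independent conditions in degree $d-3-a$. By duality, $V_a\to H^0(\widetilde C_f,\calO(a))$ is therefore onto. An identity of degree less than $d$ on $C_f$ holds in the plane.
\end{proof}

Let $\calF$ be the pullback of $\Lambda_*[2]$ by the evaluation map $A\times X\to\bbA^1$. For fixed $f$ it is the cone of the Gysin map $\Lambda_{C_f\cap X}\to\Lambda_X[2]$. Let $M$ be its direct image with compact supports on $A$.

For $f\in U_A$, the group $H^1(X,\bbF_\ell)$ is spanned by the Kummer classes of the affine components of $\Gamma$. By Lemma~\ref{lem:kummer} it injects into $H^1(C_f\cap X,\bbF_\ell)$. Let $E$ be its intersection with $W$. This is a constant subsheaf of $W$ of rank at most $e(A)$. Put $W'=E^\perp$. By duality, $M$ is a lisse sheaf on $U_A$, placed in degree $0$, with
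\[ 0\to H^2_c(X)\to M\to H^1_c(C_f\cap X)\to H^3_c(X)\to0. \]
The map $M\to W$ has image $W'$. Its kernel is an extension of constant sheaves, because $C_f\cap\Gamma$ does not depend on $f$.

\subsection{Codimension estimates}
\begin{definition}
Let $f\in U_A$. A \emph{contact divisor} of $f$ relative to $\Gamma$ is a non-zero effective divisor of degree at most $\ell e_1$, with multiplicities less than $\ell$ and no component in $\Gamma$, whose intersection number with $C_f$ is divisible by $\ell$ at every point of $X$. We write $A^\circ\subset U_A$ for the set of $f$ with no contact divisor.
\end{definition}

\begin{lemma}\label{lem:codim}
Let $1\leq e\leq d/200$.
\begin{enumerate}
\item The $f\in U_A$ having a collection of contact divisors whose total support has degree $e$ lie in codimension at least $de/10$.
\item The $f\in A$ divisible by the square of a form of degree at least $e$ lie in codimension at least $de/12$.
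\end{enumerate}
\end{lemma}
\begin{proof}
By regularity and Bertini's theorem there is an irreducible form $\Phi\in\mathcal I_T$ of degree $\lfloor4d/5\rfloor$. The span of $A$ contains $\Gamma\Phi V_n$, with $n\geq d/6$. The codimension of a closed cone in this span is at least the codimension of its intersection with $\Gamma\Phi V_n$. So we consider $f=\Gamma\Phi u$ with $u\in V_n$.

(1) Fix the support $\Delta$. We use the closed condition that, on each component of $\Delta$, either $f$ vanishes or its order is divisible by $\ell$ outside the singular locus of $\Gamma\cup\Delta$. Then $u$ satisfies the same condition outside a fixed finite set, so $u|_\Delta$ varies in dimension at most $ne/\ell+e$. On the other hand $h^0(\calO_\Delta(n))\geq ne-e^2/2$. Letting $\Delta$ vary leaves codimension at least $\frac23ne-e^2-3e\geq de/10$.

(2) As $\Gamma\Phi$ is squarefree, $u$ is divisible by $\Delta_1^2\Delta_2$, where $\Delta_2\mid\Gamma\Phi$ and the degrees satisfy $a_1+a_2\geq e$. This has codimension at least $(2a_1+a_2)(n+3)/2-a_1(a_1+3)/2\geq ne/2$.
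\end{proof}

\subsection{A stratification}
\begin{lemma}\label{lem:strat}
Let $A$ be a frame and $e(A)\leq e\leq e_1$. Then $A^\circ$ is open. Let $K$ be a complex on $U_A$ in degrees at most $b$, and let $c\leq d(e-e(A))/6-b$. Let $A'$ range over the refinements of $A$ with $e(A')\leq e$.
\begin{enumerate}
\item If $\nu(A'^\circ,K)\geq c$ for all $A'$, then $\nu(U_A,K)\geq c$.
\item If $\nu(U_{A'},K)\geq c$ for all $A'$, then $\nu(A^\circ,K)\geq c$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a\leq\ell e_1$, consider the pairs $(f,\Delta)$ in $U_A\times\bbP(V_a)$ with all intersection numbers on $X$ divisible by $\ell$. They form a closed set. The Kummer class maps it properly to the finite \'etale cover with fibres $H^1(C_f\cap X)/H^1(X)$. Call the image $Z_a$. By Lemma~\ref{lem:kummer}, the class determines $\Delta\cap X$ modulo $\ell$. So the map is bijective over $Z_a\setminus Z_{a-1}$, and identifies this set with the contact divisors of degree $a$. The $Z_a$ are closed. It follows that $A^\circ$ is open, and that on the locally closed strata where the fibres of all $Z_a$ have constant size, the finite set $D(f)$ of contact divisors varies algebraically, up to a universal homeomorphism.

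Refine these strata by the degree of the union $\Gamma'$ of $\Gamma$ and the supports in $D(f)$. Where this degree exceeds $e$, Lemma~\ref{lem:codim}, applied to a suitable subset of $D(f)$, gives codimension at least $d\max(1,e-e(A))/10$. Every other stratum apart from $A^\circ$ maps to the space of pairs $(D(f),f|_{\Gamma'})$. The fibres are open subsets of spaces $U_{A'}$, and by Lemma~\ref{lem:codim} the base has dimension at most
\[ \dim A-\dim A'-d(e(A')-e(A))/10. \]
Now repeat the construction on each fibre, relative to $\Gamma'$.

A fibre at which the process stops is an open subset of some $A'^\circ$, and we claim that it is empty or all of $A'^\circ$. Indeed, for $f\in A'^\circ$, a contact divisor relative to an earlier curve is supported on $\Gamma'$: otherwise its part outside $\Gamma'$ would be a contact divisor relative to $\Gamma'$. So all the earlier sets $D(f)$ are determined by $f|_{\Gamma'}$.

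Consequently $2\dim A-\tp(U_A\setminus A^\circ,K)$ is at least the minimum of
\[ \frac d5\max(1,e-e(A))-b\qquad\text{and}\qquad\min_{A'\neq A}\Big(\nu(A'^\circ,K)+\frac d5\big(e(A')-e(A)\big)\Big). \]
This proves (1). For (2), the same bound and descending induction on $e(A')$ give $\nu(A'^\circ,K)\geq\min\big(c,\,d(e-e(A'))/6-b\big)$.
\end{proof}

\section{Vanishing for symmetric powers}\label{s:sym}
In this section we prove the first vanishing theorem.

\begin{proposition}\label{prop:window}
Let $A$ be a frame.
\begin{enumerate}
\item If $e(A)\leq e_0/2$ and $J/4\leq j\leq8J$, then $\Sb^j(W')$ and $Q^j(W')$ have $\nu\geq\gamma_1$ on $A^\circ$.
\item If $e(A)\leq e_0/4$ and $J/2\leq j\leq8J$, then $\nu(U_A,\Sb^j(W))\geq\gamma_1$.
\end{enumerate}
\end{proposition}

Fix $A$ with $e(A)\leq e_0/2$, and let $J/8\leq j\leq8J$. We have $M^{\otimes j}=R\Gamma_c(X^j,\calF^{\boxtimes j})$. We treat separately the configurations that concentrate on a curve of small degree and those that do not.

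\subsection{Unstable configurations}
A \emph{figure} is a closed subset $Z\subset X$ of dimension at most one. If it consists of a curve of degree $e\leq n_0$ and $i$ isolated points, its \emph{cost} is
\[ c(Z)=\kappa(n_0e-e^2/2+i). \]
If $e>n_0$ the cost is infinite. For $x\in X^j$ put $\varphi_x(Z)=\#\{a:x_a\in Z\}-c(Z)$. We call $x$ \emph{unstable} if $\varphi_x(Z)\geq j/8$ for some $Z$, and \emph{stable} otherwise. The cost does not increase under specialization, so the unstable locus $X^j_{\mathrm{un}}$ is closed.

Figures with $\varphi_x\geq0$ have $e\leq e_1$. For two such figures, B\'ezout's theorem gives $c(Z\cup Z')+c(Z\cap Z')\leq c(Z)+c(Z')$. Thus $\varphi_x$ is supermodular.

\begin{lemma}\label{lem:unstable}
For $f\in U_A$ we have $\tp(X^j_{\mathrm{un}},\calF_f^{\boxtimes j})\leq10^{-6}J-1$. For $f\in A^\circ$ the bound improves by $j/8$.
\end{lemma}
\begin{proof}
We omit the coefficients from the notation. We need three estimates for a figure $Z$ of degree at most $e_1$.

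(a) Every locally closed subset of $Z^b$ has $\tp\leq0$, and a point of $X$ has $\tp\leq-1$. Indeed, $\calF_f|_Z$ lies in degree $-2$, apart from a term in degree $-1$ with finite support.

(b) We have $\tp(X\setminus Z)\leq0$. For a curve this follows from Lemma~\ref{lem:kummer}, as it did for $X$. Removing points preserves the bound, by (a).

(c) If $Z$ is a curve and $f\in A^\circ$, then $\tp(Z)\leq-1$. Indeed, $H^0_c(Z,\calF_f)$ is the cokernel of the matrix of intersection numbers modulo $\ell$ of $C_f$ with the components of $Z$, at the points of $C_f\cap Z$. A non-zero linear form on it is a contact divisor.

Let $Z_-\subset Z_+$ be figures, where we also allow $Z_+=X$. Given a configuration $x$ in $Z_+\setminus Z_-$, supermodularity gives a largest figure $Z(x)$ maximizing $\varphi_x$ between $Z_-$ and $Z_+$. The maximum of $\varphi_x$ is upper semicontinuous. Where it is constant, a limit of maximizers is a maximizer of the same cost. So fixing the maximum and $c(Z(x))$ defines locally closed strata, on which $Z(x)$ varies algebraically up to a universal homeomorphism.

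By supermodularity again, the configurations with $Z(x)=Z$ form a disjoint union of products
\[ \Xi(Z_-,Z)\times\Xi'(Z,Z_+). \]
Here $\Xi(Z_-,Z)$ is the open set of configurations in $Z\setminus Z_-$ for which $Z$ is the largest maximizer between $Z_-$ and $Z$. Likewise $\Xi'(Z,Z_+)$ is the open set of configurations in $Z_+\setminus Z$ for which $Z$ is the largest maximizer between $Z$ and $Z_+$.

The strata of $X^j_{\mathrm{un}}$ thus have fibres made of products $\Xi(\emptyset,Z)\times\Xi'(Z,X)$ with $\varphi_x(Z)\geq j/8$. We bound each factor recursively.

Compare $\Xi'(Z,X)$ with the full power of $X\setminus Z$, to which (b) applies. This loses one degree. The complement is stratified by figures $Z'\supsetneq Z$, with fibres $\Xi(Z,Z')\times\Xi'(Z',X)$. Apply (a) to the first factor and repeat with the second.

In $\Xi(\emptyset,Z)$, first split off the $x_a$ lying at isolated points of $Z$. Each gains one degree, by (a). What remains is $\Xi(\emptyset,\Delta)$, where $\Delta$ is the curve in $Z$. Compare it with the full power of $\Delta$, to which (a) or (c) applies. The complement is stratified by figures $Z'\subsetneq\Delta$ with $\varphi_x(Z')>\varphi_x(\Delta)$, with fibres $\Xi(\emptyset,Z')\times\Xi'(Z',\Delta)$. Apply (a) to the second factor and repeat with the first. Since $\varphi_x$ increases, at least $j/8$ indices end at isolated points or on the last curve. If $f\in A^\circ$, each of them gains one degree.

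It remains to add up the losses along a branch of the two recursions. The curves move in dimension at most $e_1(e_1+3)/2$ in total. Each new isolated point carries at least $\kappa$ indices, and these sets of indices are disjoint. So there are at most $j/\kappa$ isolated points and at most $2e_1+j/\kappa$ steps. The loss is at most $e_1^2+5e_1+5j/\kappa\leq10^{-6}J-1$.
\end{proof}

\subsection{Stable configurations}
Let $0\leq s\leq3\gamma_1$. Define a complex on $A$ by
\[ \calG=R\Gamma_c\big(X^j\setminus X^j_{\mathrm{un}},\calF^{\boxtimes j}\big)_{h\mathfrak S_j}\otimes M^{\otimes s}, \]
where cohomology is taken relative to $A$. It lies in degrees at most $2(j+s)\leq17J$.

\begin{lemma}\label{lem:stable}
For every refinement $A'$ with $e(A')\leq e_0$ we have $\nu(U_{A'},\calG)\geq J/100$.
\end{lemma}
\begin{proof}
\emph{The sieve.} Over the open set $A'_{\mathrm{red}}$ of reduced curves, the singular points outside $T$ form a finite scheme. Let $\mathcal A$ be the direct image of its constant sheaf. The Koszul complex of the unit section is a resolution
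\begin{equation}\label{eq:sieve1}
0\to\Lambda_{U_{A'}}\to\Lambda_{A'_{\mathrm{red}}}\to\mathcal A\to\wedge^2\mathcal A\to\cdots.
\end{equation}
The term $\wedge^k\mathcal A$ is the direct image with compact supports of a sign sheaf on the space of pairs $(f,\Sigma_0)$, where $\Sigma_0$ is a set of $k$ such singular points. By \S\ref{ss:plane} this space has dimension at most
\[ N-|T|h-k\leq\dim A'-k+L,\qquad L=|T|(2m+2)+de_0+1\leq J/999. \]
So the terms with $k>20J$ contribute to $\tp(U_{A'},\calG)$ at most $2\dim A'-J$.

Let $k\leq20J$, and stratify the space of those $\Sigma_0$ that occur for some reduced $f$. The $f\in A'$ singular along such a $\Sigma_0$ form an affine space. So allowing non-reduced $f$ does not change the dimension bound. We now use the resolution
\begin{equation}\label{eq:sieve2}
0\to\Lambda_{A'_{\mathrm{red}}}\to\Lambda_{A'}\to\mathcal B_1\to\mathcal B_2\to\cdots.
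\end{equation}
Here $\mathcal B_r$ is the direct image of the constant sheaf on the space of chains of divisors $0<\Delta_1<\dots<\Delta_r=\Delta$ with $\Delta^2\mid f$. This space is finite over $A'$, and the sequence is exact because the poset of such divisors is empty or has a maximum. The chains with $\deg\Delta=e$ have length at most $e$ and move in dimension at most $e(e+3)/2$.

By Lemma~\ref{lem:codim}, the chains with $\deg\Delta>1200J/d$ lie over codimension at least $100J$. They contribute at most $2\dim A'-200J+5k+d+17J\leq2\dim A'-J$.

The remaining terms are indexed by parameters $\beta=(\Sigma_0,\Delta_\bullet)$, with $f$ in an affine space $A_\beta$. On a stratum of parameters where $\dim A_\beta$ is constant,
\begin{equation}\label{eq:noloss}
2\dim\{(\beta,f)\}+k+r\leq2\dim A'+2L+O(J^2/d^2).
\end{equation}

\emph{Fourier expansion.} We have $\calF=R\Gamma_c(\bbG_m,\calL_\psi(\lambda f(x)))[3]$, where $\lambda$ is the coordinate on $\bbG_m$. Expand the $s$ factors $M$ in this way, and fix their variables $(x,\lambda)$. This loses $3s$ degrees.

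Stratify the stable configurations by which $x_a$ coincide, and call each class of coinciding points a \emph{cluster}. The transpositions of the clusters of size two generate a normal subgroup of the stabilizer of a stratum, of order prime to $\ell$. So we may pass to their coinvariants. The multiplication $(\Lambda_*\otimes\Lambda_*)_{\mathfrak S_2}\to\Lambda_*$ is an isomorphism, as one checks on stalks. A cluster of size two therefore carries the complex $\calF[2]$.

Expand every $\calF$ and integrate over $f\in A_\beta$. Apart from the shifts, the result lies in degree $2\dim A_\beta$. It is supported on the $(x,\lambda)$ for which
\[ \xi=\sum_a\lambda_a\,\mathrm{ev}_{x_a}, \]
the sum including the $s$ fixed terms, is constant on $A_\beta$.

\emph{The support.} Let $\Sigma$ consist of $\Sigma_0$ and all the $x_a$, so $|\Sigma|\leq29J$. Put $k_0=\lfloor d/60\rfloor$, and choose a curve $\Gamma_0$, possibly empty, maximizing $|\Sigma\cap\Gamma_0|-k_0\deg\Gamma_0$. Then $\deg\Gamma_0\leq1800J/d$, and Lemma~\ref{lem:interp} applies to $\Sigma\setminus\Gamma_0$.

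Let $Z$ be the curve $\Gamma_0\cup\Delta\cup\Gamma'$. Let $Z_0$ consist of $\Sigma_0$, $T$ and the $s$ fixed points. Suppose that a cluster lies at $y\notin Z\cup Z_0$. Choose $u\in V_{3k_0}$ vanishing on $\Sigma\setminus\Gamma_0$ except at $y$. Choose $\Phi\in\mathcal I_T$ of degree $\lfloor4d/5\rfloor$ with $\Phi(y)\neq0$. The polynomial $\Gamma'\Phi(\Delta\Gamma_0u)^2$ has degree at most $d$ and is parallel to $A_\beta$. It vanishes on $\Sigma$ except at $y$. Hence the coefficient of $\mathrm{ev}_y$ in $\xi$ is zero.

Fix $\Gamma_0$, losing $O(J^2/d^2)$ degrees. Each cluster contributes twice the dimension of its variables, minus its shift.
\begin{itemize}
\item A cluster of size $c\geq3$ either lies on $Z\cup Z_0$ or has $\sum\lambda_a=0$. It contributes at most $2(c+1)-3c\leq-c/3$.
\item A cluster of size two lies on $Z\cup Z_0$. It contributes at most $4-5=-1$.
\item A single point contributes $-1$ if it lies in $Z_0$. Otherwise it lies on $Z$ and contributes at most $1$.
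\end{itemize}
We have $\deg Z\leq3001J/d$. By stability, fewer than $j/8+J/1000$ of the $j$ points lie on $Z$. So the clusters contribute at most
\[ -\frac j3+\frac43\Big(\frac j8+\frac J{1000}\Big)\leq-\frac J{48}+\frac J{750}. \]
Adding \eqref{eq:noloss} and the losses $3s+O(J^2/d^2)$ gives at most $2\dim A'-J/100$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:window}}
On $U_A$, the cone of $\calG\to(M^{\otimes j})_{h\mathfrak S_j}\otimes M^{\otimes s}$ is bounded by Lemma~\ref{lem:unstable}. In particular $\calG$ lies in degrees at most $10^{-6}J$ there. Lemma~\ref{lem:stable} and Lemma~\ref{lem:strat}-(2), with $e=e_0$, give $\nu(A^\circ,\calG)\geq\gamma_1$. The second bound of Lemma~\ref{lem:unstable} then gives
\[ \nu\big(A^\circ,(M^{\otimes j})_{h\mathfrak S_j}\otimes M^{\otimes s}\big)\geq\gamma_1. \]

We claim that $h_i(A^\circ,S^j(M)\otimes M^{\otimes s})=0$ for $i<\gamma_1$, $J/8+i\leq j\leq8J$ and $s\leq3\gamma_1-i$. In the spectral sequence for the homotopy orbits, this group receives no differential. It maps to subquotients of the groups
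\[ h_{i-b-1}\big(A^\circ,H_b(\mathfrak S_j,M^{\otimes j})\otimes M^{\otimes s}\big),\qquad b\geq1. \]
These vanish by \eqref{eq:DL}, Lemma~\ref{lem:cross} and induction on $i$. The claim follows.

The kernel of $M\to W'$ is an extension of constant sheaves. The Koszul resolutions of $S^j(W')$ and $W'^{\otimes s}$ therefore give $\nu(A^\circ,S^j(W')\otimes W'^{\otimes s})\geq\gamma_1$ for $J/8+2\gamma_1\leq j\leq8J$ and $s\leq2\gamma_1$. Lemmas~\ref{lem:cross} and~\ref{lem:res} now give (1).

For (2), consider a refinement with $e(A')\leq e_0/2$. On it, $\Sb^j(W)$ is an extension of sheaves $\Sb^{j-a}(W')$ with $0\leq a\leq\ell e_0$. Apply (1) and Lemma~\ref{lem:strat}-(1).\qed

\section{Degeneration to cuspidal curves}\label{s:mid}
In this section we extend the vanishing of truncated symmetric powers to almost all degrees.

\begin{proposition}\label{prop:middle}
Let $A$ be a frame with $T=\emptyset$ and $e(A)\leq\delta d$. Then $\nu(U_A,\Sb^j(W))\geq\gamma$ for $J\leq j\leq\tau(W)-J$.
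\end{proposition}

\subsection{Two lemmas}
Let $B$ be the space of smooth affine curves $y^m+x^{m+1}+(\text{terms of lower weight})=0$. They have genus $h$ and one point at infinity. We call their compactifications \emph{tails}. Let $W_B$ be the local system of their $H^1$, and put $r=\tau(W_B)=2h(\ell-1)$.

\begin{lemma}\label{lem:tails}
We have $H^0(B,\Sb^a(W_B))=0$ for $0<a<r$.
\end{lemma}
\begin{proof}
The variety $B$ is the complement in an affine space of an irreducible discriminant, whose general point is a curve with one node. Weighted scaling contracts this affine space, and $W_B$ is equivariant. An equivariant finite \'etale cover of the affine space is trivial. By purity and the Picard--Lefschetz formula, the monodromy group is therefore generated by one conjugacy class of transvections.

The total space of the affine curves over $B$ is also the complement of an irreducible hypersurface in an affine space. So its $H^1$ restricts to zero on the fibres. An invariant class extends to the total space, because of the section at infinity. Hence $W_B$ has no invariants, and the vanishing cycles span it. They are conjugate, so $W_B$ is irreducible. By McLaughlin's theorem \cite{Mc}, an irreducible subgroup of $\mathrm{Sp}_{2h}(\bbF_\ell)$ generated by transvections is the whole group.

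The $\mathrm{SL}_2(\bbF_\ell)$-modules $\Sb^a(\bbF_\ell^2)$ are irreducible. So in a symplectic basis the invariants of $\mathrm{SL}_2(\bbF_\ell)\wr\mathfrak S_h$ are spanned by the elementary symmetric functions of the $(x_iy_i)^{\ell-1}$. Only the first and the last are fixed by $x_1\mapsto x_1+x_2$, $y_2\mapsto y_2-y_1$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $Z$ be a variety and $G$ a constructible sheaf on $Z\times\bbA^a$. Let $F$ be a sum of functions on $Z\times\bbA^a\times\bbA^b$, each involving at most one coordinate of $\bbA^b$. Let $\pi$ be the projection to $\bbA^{a+b}$. Then the costalk at the origin of
\[ K=R\pi_!\big(G\otimes\calL_\psi(F)\big)\otimes\Lambda_*^{\boxtimes b} \]
lies in degrees at most $2\dim Z+2a+b$.
\end{lemma}
\begin{proof}
Extend scalars to the completed algebraic closure of $\overline\bbF_q((\varpi))$, and let $D$ be the open unit disc. By Berkovich's comparison theorem \cite[\S3]{Be2}, the stalk at the origin of a constructible complex defined over $\overline\bbF_q$ is its cohomology on $D^{a+b}$. By duality, the costalk of $K$ is $R\Gamma_c(D^{a+b},K)$. Here and below we use the analytic duality, base change, K\"unneth and comparison theorems, and the fact that $H^n_c$ vanishes above twice the dimension \cite[\S\S5.3, 7.1, 7.3, 7.5, 7.7]{Be1}.

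Project $Z^{\mathrm{an}}\times D^{a+b}$ to $Z^{\mathrm{an}}\times D^a$. On a geometric fibre, the coefficients are a sum of copies of an external product of $b$ complexes $\calL\otimes\Lambda_*$, with $\calL$ lisse on $D$. Such a complex is the cone of the Gysin map $\calL_0[-2]\to\calL$. This map is onto on $H^2_c$, since its dual $H^0(D,\calL^\vee)\to\calL_0^\vee$ is injective. So each factor has compactly supported cohomology in degrees at most $1$.
\end{proof}

\subsection{The degeneration}
Fix $A$ as in Proposition~\ref{prop:middle}. Put $e=e(A)$ and $a=\lfloor\delta d\rfloor$. Choose a general set $\Pi\subset X$ of $\lfloor d/(m+4)\rfloor^2$ points. Then \eqref{eq:fat} holds for each subset of $\Pi$, and no curve of degree $a$ contains $\dim V_a$ of its points. Cusps at these points account for almost all of the genus:
\begin{equation}\label{eq:fill}
2(g-|\Pi|h)\leq10d^2/m.
\end{equation}
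By \eqref{eq:fat}, the map $f\mapsto(f_p)_{p\in\Pi}$ has a linear section $\sigma$ with values in $\Gamma V_{d-e}$. For $t\in\bbA^\Pi$, let $t\cdot f$ be obtained from $f$ by adding an element of the image of $\sigma$, chosen so that each term of weight $w$ in $f_p$ is multiplied by $t_p^{m(m+1)-w}$. This is a linear action of the multiplicative monoid $\bbA^\Pi$, and it preserves $A$.

For $T\subset\Pi$, let $U_T\subset A$ be the set of curves with cusps at $T$ and no other singularities. Let $P_T$ be the projectivization of the space of $f\in\mathrm{span}(A)$ with no terms of weight less than $m(m+1)$ at $T$. It contains $U_T$ as an open set. Say that $f$ is \emph{clean} at $p$ if the coefficients $\alpha,\beta$ of $y^m,x^{m+1}$ in $f_p$ are non-zero and the affine curve $f_p=0$ is smooth. Scaling $x$ and $y$ by $\alpha/\beta$ then turns this curve into a point of $B$.

Fix $T_0\subset\Pi$, and let $\Pi'=\Pi\setminus T_0$. Let $Y\subset P_{T_0}\times\bbA^{\Pi'}$ be the set of $(f,t)$ such that $f\in A$ has cusps at $T_0$, $f$ is clean wherever $t_p=0$, and $C_{t\cdot f}$ is smooth outside $T_0\cup\{p:t_p=0\}$.

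Modify the family of curves $C_{t\cdot f}$ by blowing up $T_0$, and by the weighted blow-up of $(x,y,t_p)$ with weights $(m,m+1,1)$ at each $p\in\Pi'$. When $t_p=0$ and $f$ is clean at $p$, this resolves the cusp and attaches the tail $f_p=0$ at one point. Near that point we have coordinates
\[ x=s^mw,\qquad y=s^{m+1}w,\qquad t_p=st', \]
and the curve is $w^m(\alpha+\beta w)+O(s,t')=0$ with $w\neq0$. We can solve for $w$, so the family is the node $st'=t_p$. It follows that the other singular points form a closed set, that $Y$ is open, and that over $Y$ we have a family of curves of compact type.

Its $H^1$ is a local system $W$ on $Y$. On the divisor $t_p=0$ it has an orthogonal summand $W_p$ coming from the tail. The constructible sheaf $H=H^1(C_{t\cdot f},\bbF_\ell)$ is the subsheaf of $W$ orthogonal to the $W_p$.

Let $Y_T$ be the stratum where $t_p=0$ exactly for $p\in T$. Taking $t\cdot f$, the tails, and the remaining $t_p$ gives an isomorphism
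\begin{equation}\label{eq:strata}
Y_T\cong U_{T_0\cup T}\times B^T\times\bbG_m^{\Pi'\setminus T},\qquad W|_{Y_T}=W\boxplus W_B^{\boxplus T}.
\end{equation}
Let $R=\Lambda_*^{\boxtimes\Pi'}$ be the derived direct image on $Y$ of the constant sheaf on $Y_\emptyset$.

\subsection{A Lefschetz argument}
\begin{lemma}\label{lem:lefschetz}
If $j\geq J$, then $H^i(Y,\Sb^j(H)\otimes R)=0$ for $i<\gamma$.
\end{lemma}
\begin{proof}
\emph{Reduction to stalks.} Put $n=\dim Y$. Locally, $\Sb^j(H)\otimes R$ is a sum of external products of complexes $\Lambda_*$ and $\Lambda_!$ in the variables $t_p$. So it is perverse after a shift by $n$. Its derived direct image $\mathcal K$ on $P_{T_0}\times\bbA^{\Pi'}$ thus lies in ${}^pD^{\geq n}$, and the restriction $\mathcal K_0$ to $t=0$ lies in ${}^pD^{\geq\dim P_{T_0}}$ \cite[\S4.1]{BBD}.

The complex $\mathcal K$ is equivariant for $(f,t)\mapsto(\lambda^{-1}\cdot f,\lambda t)$, since this action fixes $t\cdot f$. Its direct image on $\bbA^{\Pi'}$ is therefore equivariant for scaling. By contraction and proper base change, the group in the lemma is $H^i(P_{T_0},\mathcal K_0)$. By Artin vanishing, it injects into the cohomology of any linear subspace of dimension at least $i$.

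By \eqref{eq:fat} and Bertini's theorem, there is $f_1\in V_{d-e-a}$ which is smooth outside $\Pi$ and has $(\Gamma f_1)_p=y^m+x^{m+1}$ for all $p\in\Pi$. It is irreducible. Fix a point $y^m+x^{m+1}+\phi$ of $B$, and let $\sigma_p$ be the component of $\sigma$ at $p$. We use the linear subspace formed by
\[ f=\Gamma f_1u+\sum_{p\in\Pi'}u(p)\,\sigma_p(\phi),\qquad u\in V_a\setminus0. \]
Its dimension is at least $\gamma$. So it suffices to show that the stalk of $\mathcal K$ at each such point $o=(f,0)$ lies in degrees at least $\gamma$. Let $K$ be the extension by zero of $R\mathcal Hom(\Sb^j(H)\otimes R,\Lambda)$. By duality, we must show that its costalk at $o$ lies in degrees at most $2n-\gamma$.

\emph{A local splitting.} We have $0\cdot f=\Gamma f_1u$. Write $\Pi'=\Pi_c\sqcup\Pi_b$, where $\Pi_b$ is the set of zeros of $u$. Then $|\Pi_b|\leq\dim V_a$, and $f$ is clean at $\Pi_c$. Work over the strict henselization $\Omega$ at $o$, with the family $C_{t\cdot f}$ modified at $\Pi_c$ only. Its closed fibre contains, with multiplicity one, the tails at $\Pi_c$ and a curve birational to $C_{f_1}$.

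A class in $H^1$ of a tail extends by zero to the closed fibre. A class in $H^1(\widetilde C_{f_1})$ extends to a class that vanishes on the normalizations of the other components. By proper base change these classes give sections of $W$ on $Y\cap\Omega$. Their cup products are unchanged, since the trace map is compatible with specialization. We obtain an orthogonal decomposition
\[ W=\bigoplus_{p\in\Pi_c}W_p\oplus H^1(\widetilde C_{f_1})\oplus W_{\mathrm r} \]
on $Y\cap\Omega$, in which all summands but the last are constant and $W_p$ extends the summand given by the tail. Comparing genera,
\[ v:=\operatorname{rank}W_{\mathrm r}\leq2d(a+e)+2h|\Pi_b|\leq5\delta d^2. \]

The subsheaf $H$ splits in the same way. Its summand at $p\in\Pi_c$ is $W_p$ extended by zero from $t_p\neq0$. Call its last summand $H_{\mathrm r}$. Decompose $\Sb^j(H)$ according to the degrees in the summands. For one piece, let $\Pi_+\subset\Pi_c$ be the set of $p$ with positive degree. By \eqref{eq:fill}, the summands other than the $W_p$ can take up degree at most $J/2$. Hence
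\begin{equation}\label{eq:many}
|\Pi_+|\geq J/(2r).
\end{equation}

Stratify by the set $T\subset\Pi_b$ of $p$ with $t_p=0$. On a stratum, the corresponding piece of $K$ is an extension of complexes
\begin{equation}\label{eq:piece}
\Sb^s(H_{\mathrm r})\otimes G[-i]\otimes\Lambda_Y\otimes\Lambda_*^{\boxtimes\Pi_+},\qquad s\leq\ell v,\quad0\leq i\leq|\Pi_b|.
\end{equation}
Here $G$ is a sheaf not involving the $t_p$ with $p\in\Pi_+$. It is the product of truncated powers of the tails at $T$, the factors $\Lambda_!$ at $\Pi_c\setminus\Pi_+$, and the indicator sheaf of the stratum. Since $H_{\mathrm r}$ is a summand of $H$, Lemma~\ref{lem:cross} lets us replace $\Sb^s(H_{\mathrm r})$ by $H^{\otimes s}$.

\emph{Reduction to Lemma~\ref{lem:local}.} The plane curves over $Y$ are irreducible. So $H$ is obtained by extensions from $R\Gamma(C_{t\cdot f})[1]$ and $\Lambda[\pm2]$. The first of these is the direct image from $\bbP^2$ of the indicator sheaf of the condition $(t\cdot f)(x)=0$.

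On our stratum in $\Omega$, the set $Y$ is defined by conditions not involving $t_p$ for $p\in\Pi_c$, which we include in $G$, and by the absence of singular points outside $T_0\cup T\cup\Pi_c$. Resolve the last condition as in \eqref{eq:sieve1} and \eqref{eq:sieve2}. Only few terms are non-zero on $\Omega$. A divisor $\Delta$ with $\Delta^2\mid t\cdot f$ specializes to one whose square divides $\Gamma f_1u$, so $\deg\Delta\leq a+e$. For a reduced curve, the sections constructed above show that the genera of the components of its modification add up to at least $g-|T_0|h-v/2$. So it has at most $v/2+d$ singular points outside $T_0\cup\Pi_c$.

All the conditions now imposed are linear in $t\cdot f$. Express them as integrals of $\calL_\psi$ over the dual vector spaces; the shift cancels twice the dimension of these spaces. A linear form in $t\cdot f$ is a sum of functions each involving at most one $t_p$. So Lemma~\ref{lem:local} applies, and bounds the degrees of the costalk of \eqref{eq:piece} by
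\[ 2n-|\Pi_+|+|\Pi_b|+3\ell v+5(v/2+d)+(a+e)(a+e+4). \]
By \eqref{eq:many} this is at most $2n-J/(2r)+50\ell\delta d^2$, which is at most $2n-\gamma$ since $\delta$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:middle}}
Since $W$ is self-dual, $\Sb^j(W)$ is self-dual and isomorphic to $\Sb^{\tau(W)-j}(W)$. So we may assume $j\leq(\ell-1)g$, and use ordinary cohomology. For $T_0\subset\Pi$ and $J/2\leq j'\leq j$, put $w=|T_0|-(j-j')/r$. We show by descending induction on $|T_0|$ that, whenever $w\geq0$,
\[ H^i(U_{T_0},\Sb^{j'}(W))=0\qquad\text{for }i<\gamma-w. \]
The case $T_0=\emptyset$, $j'=j$ is the proposition.

We may assume $w<\gamma$. Then $|T_0|\leq g/(2h)+\gamma$, so $T_0$ is regular by \eqref{eq:fat}, because $1/\sqrt2<3/4$. Fixing the coefficients of the cusps fibres $U_{T_0}$ into spaces $U_{A'}$ attached to frames. So for $j'\leq J$ the claim follows from Proposition~\ref{prop:window}-(2).

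Let $j'>J$, and put $\mathcal M=\Sb^{j'}(W)$ on $Y$. On the closure of $Y_T$, the sheaf $\mathcal M$ is graded by the degrees $j_p$ in the summands $W_p$, $p\in T$. Let $\mathcal M_T$ be the part where all these degrees are positive. Restriction and projection give a sequence
\[ 0\to\Sb^{j'}(H)\to\mathcal M\to\bigoplus_{|T|=1}\mathcal M_T\to\bigoplus_{|T|=2}\mathcal M_T\to\cdots. \]
It is exact, because on a stalk each multidegree gives the augmented cochain complex of a simplex.

Tensor it with $R$. By \eqref{eq:strata}, the cohomology of $\mathcal M\otimes R$ contains the group we want as a summand. The first term is covered by Lemma~\ref{lem:lefschetz}. The complex $R\Gamma(Y,\mathcal M_T\otimes R)$ is an extension of complexes $R\Gamma(Y_T,\mathcal M_T)[-i]$ with $i\geq0$. So it suffices to show that $H^i(Y_T,\mathcal M_T)=0$ for $i<\gamma-w$ and $1\leq|T|\leq\gamma+1$.

Apply the K\"unneth formula to \eqref{eq:strata}, in a multidegree $(j_p)$ in which exactly $w'$ of the $j_p$ are less than $r$. By Lemma~\ref{lem:tails}, the cohomology of $B^T$ begins in degree at least $w'$. The factor $U_{T_0\cup T}$ carries $\Sb^{j''}(W)$, where
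\[ j''=j'-\sum j_p\geq J-(\gamma+1)r\geq J/2. \]
Its parameter lies between $w$ and $w+w'$. By induction its cohomology begins in degree at least $\gamma-w-w'$, as required.\qed

\section{An acyclic lattice}\label{s:lattice}
In this section we prove Theorem~\ref{thm:B}-(1). On $U_d$, identify $W$ with $\Pic(C_f)[\ell]$, and view $\Ql[W]$ as the sheaf of functions on $W$. Restrict a function to $\calE_d$, and restrict its finite Fourier transform to $\calE'_d$. This defines a complex over $\bbF_q$, in degrees $0$ and $1$,
\[ \mathcal C=\big[\Ql[W]\longrightarrow\Ql[\calE_d]\oplus\Ql[\calE'_d]\big], \]
whose terms are the direct images of the constant sheaves. Theorem~\ref{thm:B}-(1) follows from the next statement.

\subsection{Acyclicity}
\begin{proposition}\label{prop:lattice}
We have $\nu(U_d,\mathcal C)\geq\gamma$.
\end{proposition}
\begin{proof}
Restriction to the line at infinity fibres $U_d$ into spaces $U_A$. By Lemma~\ref{lem:strat}-(1), it is enough to show that $\nu(A^\circ,\mathcal C)\geq\gamma$ for each frame with $T=\emptyset$ and $e(A)\leq\delta d/2$. Call a sheaf on $A^\circ$ \emph{acyclic} if it has $\nu\geq\gamma$.

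\emph{Some acyclic sheaves.} By Proposition~\ref{prop:window}, $Q^a(W')$ is acyclic for $J\leq a\leq3J$. By Proposition~\ref{prop:middle} and Lemma~\ref{lem:strat}-(2), so is $\Sb^a(W)$ for $J\leq a\leq\tau(W)-J$.

The algebra $\Sb(W)$ is free over the constant algebra $\Sb(E)$. The $b$-th term of the minimal resolution of $\bbF_\ell$ over $\Sb(E)$ is generated in degrees at most $\ell b$. Hence $\Sb^a(W/E)$ is acyclic for $2J\leq a\leq\tau(W)-J$. Since $W/E=W'^\vee$, it follows that $\Sb^a(W')$ is acyclic for $J\leq a\leq\tau(W')-2J$.

\emph{The lattice.} Over $A^\circ$, the fibre of $\calE_d$ is $E$. Indeed, a point of $\calE_d$ is the Kummer class of a form of degree $\ell e_1$ that meets $C_f$ in $\ell$ times a divisor. There is no contact divisor, so modulo $\ell$ this form is supported on $\Gamma$. Conversely, every element of $E$ comes from a form of degree at most $\ell e(A)$.

Let $I$ be the augmentation ideal of $\bbZ_\ell[W']$, and put $L=\bbZ_\ell[W]\,I^J$. Then $L\otimes\Ql$ consists of the functions whose Fourier transform vanishes on $E$. We claim that the restriction map
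\[ \rho:L/\ell L\to\bbF_\ell[E] \]
is onto, with acyclic kernel. Granting this, $L\to\bbZ_\ell[E]$ is onto. Its kernel $L_0$ is a lisse $\bbZ_\ell$-sheaf with acyclic reduction, so $L_0$ is acyclic by Nakayama's lemma. As $\mathcal C\simeq L_0\otimes\Ql$ on $A^\circ$, the proposition follows.

\emph{Proof of the claim.} Filter $L/\ell L$ by the images $L^a$ of $\bbZ_\ell[W]I^a$, $a\geq J$. The graded pieces are those of Lemma~\ref{lem:ring} for $W'$, tensored with the constant sheaf $\bbF_\ell[W/W']$. So the quotient by $L^{\tau(W')-3J}$ is acyclic.

The map $L^{\tau(W')-3J}\to\bbF_\ell[W]\bar I^{\tau(W')-3J}$ is an isomorphism on graded pieces. Its target consists of the functions on $W$ which have degree at most $3J$ on each coset of $W'$. It contains the sheaf $\mathcal P$ of functions of degree at most $3J$ on $W$. Filter the quotient by the degree along $W'$. The pieces are constant sheaves tensored with $\Sb^b(W'^\vee)$, where $3J-\tau(E)\leq b\leq3J$. They are acyclic.

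Finally, $\mathcal P\to\bbF_\ell[E]$ is onto. Choose coordinates $y$ on $W/E$, and complete them by coordinates $z$ to coordinates on $W$. The kernel is spanned by the reduced monomials $y^\alpha z^\beta$ with $\alpha\neq0$ and $|\alpha|+|\beta|\leq3J$. The filtration by $|\beta|$ is preserved by monodromy. By Lemma~\ref{lem:res}, its pieces are sums of sheaves $Q^a(W')$ with $3J-\tau(E)-\ell\leq a\leq3J$. These are acyclic as well.
\end{proof}

\section{The Hadamard norm and point counts}\label{s:count}
In this section we work over $\bbF_q$, with $q>\ell$. Implied constants depend only on $\ell$.

\subsection{Total degrees}
For a variety $Y$, let $\|Y\|$ be the total number of zeros and poles of $Z_Y(t)$.

\begin{proposition}\label{prop:degree}
Each of $\|\widetilde U_d\|$, $\|\calE_d\|$ and $\|\calE'_d\|$ is at most $\exp(O(d^2))$.
\end{proposition}

\begin{lemma}\label{lem:dwork}
Let $Y\subset\bbA^n$ be defined by at most $n$ equations of degree at most $\ell$, where $n=O(d^2)$. Let $\Theta\subset\bbA^1$ be \'etale over $\bbF_q$, of degree less than $\ell$. Let $f$ and $(\Delta_\vartheta)_{\vartheta\in\Theta}$ be forms of degrees $d$ and at most $\ell d$, depending affine-linearly on $\bbA^n$ and defined over $\bbF_q$ as a family. Let $Y'\subset Y$ be the constructible set where $C_f$ is smooth and every finite local intersection number of $C_f$ with a $\Delta_\vartheta$ is divisible by $\ell$. Then $\|Y'\|\leq\exp(O(d^2))$.
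\end{lemma}
\begin{proof}
The curve $C_f$ is smooth if and only if $x^{3d},y^{3d},z^{3d}$ lie in the ideal of $f$ and its partial derivatives. The coefficients expressing this form an affine space of constant dimension. Adding them as $O(d^2)$ variables, with quadratic equations, we may assume that $C_f$ is always smooth.

\emph{Inclusion-exclusion.} For $i$ prime to $\ell$, consider the pairs $(\vartheta,p)$ with intersection number exactly $i$. Divide them into boundedly many \emph{types} by choosing a closed point of $\Theta$, the first affine chart containing $p$, and the first non-zero partial derivative of $f$. A pair of a given type is described uniquely by a block of $O(i)$ variables subject to $O(i)$ equations. The variables are $\vartheta$, the two coordinates of $p$, the Taylor coefficients $c_1,\dots,c_i$ of the branch of $C_f$, and two inverses. Each equation has degree $O(d)$ in $p$, weighted degree at most $i$ in the $c_a$ (with $c_a$ of weight $a$), and bounded degree in all other variables.

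A finite set with a Frobenius action is empty if and only if $\det(1-\mathrm{Frob})\neq0$ on its permutation representation, and the determinant is then $1$. Expand these determinants in exterior powers. This writes $|Y'(\bbF_{q^\mu})|$ as a signed sum over families $(k_\alpha)$ indexed by the types, with $\sum i_\alpha k_\alpha=O(d^2)$ by B\'ezout's theorem. There are $\exp(O(d^2))$ such families.

For one family, take $k_\alpha$ blocks of type $\alpha$, and let $G=\prod\mathfrak S_{k_\alpha}$ permute them. Introduce a multiplier for each equation, and let $F$ be the sum of the equations times their multipliers. The term attached to the family is a fixed power of $q^\mu$ times
\[ \frac1{|G|}\sum_{\sigma\in G}\mathrm{sgn}(\sigma)\sum_{\mathrm{Frob}^\mu x=\sigma x}\psi(\mathrm{Tr}\,F(x)), \]
where $\psi$ now has values in characteristic zero. Here $x$ runs over an affine space of dimension $O(d^2)$. Split it into coordinate tori $\bbG_m^b$, and replace $G$ by their stabilizers.

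\emph{Dwork's trace formula.} Define the \emph{weight} $w$ of a monomial as its degree in the multipliers. The monomials of $F$ have weight one. They lie in the cone defined by the following inequalities. The degree in $\bbA^n$ is $O(w)$. In a block of weight $w'$, the degree in $p$ is $O(dw')$, the weighted degree in the $c_a$ is at most $iw'$, and the degree in the other variables is $O(w')$.

Let $\Psi$ be Dwork's operator for $F$ on the Banach space $\mathcal B$ spanned by the monomials in this cone \cite{Bo,AS}. It commutes with $G$. On a torus, the inner sum above is $\det(q^\mu-\sigma)\,\mathrm{Tr}(\sigma^{-1}\Psi^\mu\mid\mathcal B)$. The proof is the usual one: the sum of $x^u$ over the Teichm\"uller solutions of $x^{q^\mu}=\sigma x$ is $\det(q^\mu-\sigma)$ if $u=(q^\mu-\sigma)u'$ with $u'$ integral, and is zero otherwise; and if $u$ lies in the cone, so does $u'$.

Hence $Z_{Y'}$ is an alternating product of $\exp(O(d^2))$ Fredholm determinants of $\Psi$ on spaces $(\mathcal B\otimes\wedge^a\bbZ^b)^{\mathrm{sgn}}$, with the variable scaled by $q^{O(d^2)}$. The reciprocal zeros and poles of $Z_{Y'}$ divide $q^{\dim Y'}$ \cite[XXI, \S5]{SGA7}. So only reciprocal zeros of $q$-adic slope at most some integer $s=O(d^2)$ matter.

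Dwork's estimate places the Newton polygon above the polygon whose slopes are the weights of a monomial basis. This also holds on isotypic parts, since $G$ preserves weights. If $b_w$ is the dimension in weight $w$, the number of reciprocal zeros of slope at most $s$ is therefore at most
\[ \sum_{w\leq s}(s+1-w)b_w\leq(s+1)2^s\sum_wb_w2^{-w}. \]

\emph{Counting orbits.} We have $b_w\leq2^bo_w$, where $o_w$ is the number of $G$-orbits of pairs consisting of a coordinate torus and a monomial of weight $w$. The number of monomials in the $c_a$ of weighted degree at most $iw$ is at most
\[ 2^{w/3}\prod_{a\leq i}\big(1-2^{-a/(3i)}\big)^{-1}\leq2^{w/3}\exp(O(i)). \]
So for a single block, the sum of $2^{-w}$ over all pairs is at most $C_1^id^2$, with $1\leq C_1=O(1)$. For $0<u\leq1/2$, the corresponding sum over multisets of $k$ such pairs is at most $u^{-k}\exp(2uC_1^id^2)$, by the generating function for multisets. Take $u=(2C_1)^{-i}$ and multiply over the types. Including the variables outside the blocks,
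\[ \sum_wo_w2^{-w}\leq\exp(O(d^2))\prod_\alpha(2C_1)^{i_\alpha k_\alpha}\exp\big(2^{1-i_\alpha}d^2\big)=\exp(O(d^2)).\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Consider the pairs $(f,\Delta)\in U_d\times V_{\ell d}$ for which $\Delta$ cuts out $\ell$ times a divisor on $C_f$. Their total degree is $\exp(O(d^2))$, by Lemma~\ref{lem:dwork} and after subtracting the pairs with $f\mid\Delta$. They map to $\widetilde U_d$. By Riemann--Roch, each fibre over an $\bbF_{q^\mu}$-point has $q^{\mu a}(q^{\mu b}-1)$ points, where $a=\dim V_{\ell d-d}$ and $b=d^2+1-g$. The eigenvalues for $\widetilde U_d$ have absolute values between $1$ and $q^N\leq q^{3b}$. So removing this factor multiplies the total degree by at most $4$.

For $\calE_d$ let $\Theta$ be the constant scheme $\bbF_\ell^\times$, and for $\calE'_d$ let $\Theta=\mu_\ell\setminus\{1\}$. A point of either space gives classes $v_\vartheta\in\Pic(C_f)[\ell]$ with $v_{c\vartheta}=v_\vartheta^{\otimes c}$. For a vector $a=(a_\vartheta)$ with entries at most $e_1$, let $\calE_a$ be the stratum where $a_\vartheta$ is the least twist making $v_\vartheta$ effective.

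Let $Y_a$ parametrize $f\in U_d$ and monic forms $\Delta_\vartheta$ of degree $\ell a_\vartheta$, each cutting out $\ell$ times a divisor, such that every $\Delta_{c\vartheta}\Delta_\vartheta^{\ell-c}$ is the $\ell$-th power of a monic form. Fix the leading monomials, and pass to their field of definition, which has degree less than $\ell$. Lemma~\ref{lem:dwork} then bounds $\|Y_a\|$. By Lemma~\ref{lem:kummer} there is a Galois-equivariant bijection on geometric points
\[ Y_a=\coprod_{a'\leq a}\calE_{a'}\times\prod_\vartheta\bbP(V_{a_\vartheta-a'_\vartheta}). \]
Induct on $\sum a_\vartheta$. There are $O(d)$ steps, and each loses a factor $d^{O(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}-(2)}
By Proposition~\ref{prop:degree}, the quotient $Z_{\widetilde U_d}/(Z_{\calE_d}Z_{\calE'_d})$ has at most $C^{d^2}$ zeros and poles. By Theorem~\ref{thm:B}-(1) and Deligne's bound on weights \cite{De}, their reciprocals have absolute value at most $q^{N-\gamma/2}$.\qed

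\subsection{Proof of Theorem~\ref{thm:A}}
The sum in Theorem~\ref{thm:A} is $|\widetilde U_d(\bbF_q)|$. For $q$ large in terms of $C$ and $c$, Theorem~\ref{thm:B}-(2) gives
\[ |\widetilde U_d(\bbF_q)|=|\calE_d(\bbF_q)|+|\calE'_d(\bbF_q)|+O(q^{N-cd^2/4}). \]
The zero sections contribute $2|U_d(\bbF_q)|$. By Poonen's theorem, $|U_d(\bbF_q)|\geq q^N/2$ for large $d$. It remains to bound the other points.

By Lemma~\ref{lem:kummer}, such a point determines a non-zero divisor modulo $\ell$, up to a scalar. Its support $\Delta$ is a reduced curve over $\bbF_q$, of degree $e$ with $1\leq e\leq\ell e_1$. There are $q^{O(e^2)}$ choices of $\Delta$, and at most $\ell^e$ points for a given pair $(f,\Delta)$.

On the normalization of $\Delta$, the divisor of $f$ is $D_0+\ell D$. Here $D_0$ has multiplicities less than $\ell$ and is supported on the at most $e^2$ points above singularities, and $D$ is effective of degree at most $de/3$. The normalization has a finite map of degree at most $e$ to $\bbP^1$. So its zeta function at $1/(2q)$ is at most $3^e$, and there are at most $3^e(2q)^{de/3}$ choices of $D$. At most $q^e$ sections have a given divisor, and each section lifts to at most $q^{N-de+e^2/2}$ forms $f$.

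Since $\ell e_1/d$ is small, for $q\geq8$ the number of these points is at most
\[ \sum_{1\leq e\leq\ell e_1}2^{de/3}q^{N-2de/3+O(e^2)}\leq\sum_{e\geq1}q^{N-de/2}=O(q^{N-d/2}). \]
This proves Theorem~\ref{thm:A}.\qed

\begin{thebibliography}{99}
\bibitem{Ac} J. D. Achter, \emph{The distribution of class groups of function fields}, J. Pure Appl. Algebra 204 (2006).
\bibitem{AS} A. Adolphson and S. Sperber, \emph{Newton polyhedra and the total degree of the $L$-function associated to an exponential sum}, Invent. Math. 88 (1987).
\bibitem{Ba} I. Banerjee, \emph{Error terms for the motives of discriminant complements and a Cayley--Bacharach theorem}, arXiv:2403.07272.
\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
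\bibitem{Be1} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem{Be2} V. Berkovich, \emph{Vanishing cycles for formal schemes II}, Invent. Math. 125 (1996).
\bibitem{BDH} M. Bilu, R. Das and S. Howe, \emph{Zeta statistics and Hadamard functions}, Adv. Math. 407 (2022).
\bibitem{Bo} E. Bombieri, \emph{On exponential sums in finite fields II}, Invent. Math. 47 (1978).
\bibitem{BS} T. Browning and W. Sawin, \emph{A geometric version of the circle method}, Ann. of Math. 191 (2020).
\bibitem{BDFL} A. Bucur, C. David, B. Feigon and M. Lal\'in, \emph{Fluctuations in the number of points on smooth plane curves over finite fields}, J. Number Theory 130 (2010).
\bibitem{CHT} K. Christ, X. He and I. Tyomkin, \emph{On the Severi problem in arbitrary characteristic}, Publ. Math. IH\'ES 137 (2023).
\bibitem{CLM} F. Cohen, T. Lada and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.
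\bibitem{CL} H. Cohen and H. W. Lenstra, \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984.
\bibitem{DH} R. Das and S. Howe, \emph{Cohomological and motivic inclusion-exclusion}, arXiv:2204.04165.
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{SGA7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.
\bibitem{DV} A. Djament and C. Vespa, \emph{Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).
\bibitem{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
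\bibitem{FW} E. Friedman and L. Washington, \emph{On the distribution of divisor class groups of curves over a finite field}, in Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989.
\bibitem{Ho} S. Howe, \emph{Motivic random variables and representation stability II: Hypersurface sections}, Adv. Math. 350 (2019).
\bibitem{Je} S. A. Jennings, \emph{The structure of the group ring of a $p$-group over a modular field}, Trans. Amer. Math. Soc. 50 (1941).
\bibitem{LL} A. Landesman and I. Levy, \emph{The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces}, arXiv:2410.22210.
\bibitem{La} R. Lazarsfeld, \emph{Lectures on linear series}, in Complex algebraic geometry (Park City, 1993), Amer. Math. Soc., 1997.
\bibitem{Mc} J. McLaughlin, \emph{Some groups generated by transvections}, Arch. Math. 18 (1967).
\bibitem{MPPR} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
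\bibitem{Pa} I. B. S. Passi, \emph{Group rings and their augmentation ideals}, Lecture Notes in Math. 715, Springer, 1979.
\bibitem{Po} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).
\bibitem{To} O. Tommasi, \emph{Stable cohomology of spaces of non-singular hypersurfaces}, Adv. Math. 265 (2014).
\bibitem{Ty} I. Tyomkin, \emph{On Zariski's theorem in positive characteristic}, J. Eur. Math. Soc. 15 (2013).
\bibitem{VW} R. Vakil and M. M. Wood, \emph{Discriminants in the Grothendieck ring}, Duke Math. J. 164 (2015).
\end{thebibliography}

\end{document}
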